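\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter\let\c@equation\c@thm\makeatother
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\colim}{colim}
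\newcommand{\Spnp}{\mathrm{Sp}_{n,p}}
\newcommand{\Frnp}{\mathrm{Fr}_{n,p}}
\newcommand{\cSp}{\widehat{\mathrm{Sp}}{}_{n,p}}
\newcommand{\cFr}{\widehat{\mathrm{Fr}}{}_{n,p}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\fil}{\mathrm{fil}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tA}{\widetilde{\mathcal{A}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\uP}{\underline{P}}
\newcommand{\sh}[1]{\langle #1\rangle}

\begin{document}
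\title{Monochromatic homotopy theory has a sharp range of algebraicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Barthel, Schlank, and Stapleton showed that the symmetric monoidal $\infty$-category of $K(n)$-local spectra agrees with its algebraic model in the limit $p\to\infty$. We study how much of this survives at a fixed prime. For $n\ge2$ and $p>n+1$, the homotopy $k$-categories of compact objects on the two sides are equivalent, compatibly with suspension, if and only if $k\le 2p-1-n^2-n$. It follows that Franke's bound $2p-2>n^2+n$ is exactly the range in which the homotopy $2$-category of all $K(n)$-local spectra agrees with its model. For odd $p$ with $2p<n^2+n$, the triangulated category has no algebraic model of any kind. We also construct a symmetric monoidal equivalence of homotopy $k$-categories for $2p\ge n^2+(k+2)(n+1)$. This recovers the asymptotic theorem, and the bound is optimal to leading order in $n$.
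\end{abstract}

\maketitle
{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}

At a fixed height $n$, two numbers control the distance between chromatic homotopy theory and algebra: the sparsity $2p-2$ of the Adams--Novikov spectral sequence and its vanishing line $n^2+n$. Extending work of Bousfield \cite{Bou}, Franke \cite{Fra} proposed an algebraic model $\Frnp$ for the $E_n$-local category $\Spnp$, to be used when the first number exceeds the second. The $K(n)$-local category $\cSp$ has a corresponding model $\cFr$. Building on \cite{BSS1}, Barthel, Schlank, and Stapleton \cite{BSS2} proved that for each non-principal ultrafilter $\cF$ on the primes there is a symmetric monoidal equivalence
\begin{equation}\label{eq:bss}
{\prod}^{\Pic}_{\cF}\cSp\simeq{\prod}^{\Pic}_{\cF}\cFr .
\end{equation}

At a single prime one compares the homotopy $k$-categories $h_k$, whose mapping spaces are $(k-1)$-truncated. Improving on Pstr\k{a}gowski \cite{Pst}, Patchkoria and Pstr\k{a}gowski \cite{PP} proved that $h_k\Spnp\simeq h_k\Frnp$ for $k\le 2p-2-n^2-n$, and Aamb{\o} \cite{Aam} proved the $K(n)$-local analogue in the same range. These results disregard the tensor product. Barkan \cite{Bar2} constructed a symmetric monoidal equivalence $h_k\Spnp\simeq h_k\Frnp$ for $2p\ge n^2+(k+2)(n+1)+n$, and asked for the least prime at which one exists. All of these conditions are sufficient ones, obtained by arranging that obstruction groups vanish. To our knowledge it has been open whether the obstructions really occur, and even whether $p$ has to grow faster than linearly in $n$.

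\begin{thm}\label{thm:intro}
Let $n\ge2$, $p>n+1$, and $k\ge1$.
\begin{enumerate}
\item There is an equivalence $h_k\cSp^{\omega}\simeq h_k\cFr^{\omega}$ of the categories of compact objects, commuting with suspension, if and only if $k\le 2p-1-n^2-n$.
\item If $2p\ge n^2+(k+2)(n+1)$, there is a symmetric monoidal equivalence $h_k\cSp\simeq h_k\cFr$.
\end{enumerate}
\end{thm}

Part (2) is an effective form of \eqref{eq:bss}, and part (1) shows that its quadratic term is necessary. For fixed $k$, the least prime $p>n+1$ admitting a symmetric monoidal equivalence is therefore asymptotic to $n^2/2$. At height $3$, for example, the homotopy category of compact objects is equivalent to its model at $p=7$, which lies outside Franke's range, and it is not at $p=5$.

The main difficulty is to show that some obstruction is nonzero, since explicit calculation is out of reach at large heights. We find the obstructed comodules by means of algebraic $K$-theory. The first obstruction pairs with topological Hochschild homology, and to see that it is nonzero on some module it is enough to write a suitable class in $\THH$ as a trace. We manufacture such a trace from B\"okstedt's class in $K_{2p-1}(\Z)$ by repeated localization.

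\section{Main theorems and outline of the proof}

\subsection{The main theorems}

Throughout, $n\ge1$, $k\ge1$, and $p>n+1$ unless we say otherwise. As in \cite{BSS2}, $\Frnp$ is the derived $\infty$-category of quasi-periodic complexes of $(E_n)_0E_n$-comodules, $\uP$ denotes periodization, and $\cFr$ is the localization of $\Frnp$ at $\uP((E_n)_0/I_n)$.

A \emph{$k$-equivalence} between stable $\infty$-categories $\cC$ and $\cD$ is an equivalence $h_k\cC\simeq h_k\cD$ that commutes with suspension on homotopy categories. For $k\ge2$ the last condition is automatic, and the functor on homotopy categories is even exact \cite[Theorem B.6]{Pst}. Put
\[
\kappa(n,p)=\begin{cases}2p-4&\text{if }n=1,\\ 2p-1-n^2-n&\text{if }n\ge2.\end{cases}
\]

\begin{thm}\label{thm:sharp}
The categories $\cSp^\omega$ and $\cFr^\omega$ are $k$-equivalent if and only if $k\le\kappa(n,p)$.
\end{thm}

\begin{thm}\label{thm:monoidal}
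If $2p\ge n^2+(k+2)(n+1)$, there are symmetric monoidal $k$-equivalences $h_k\Spnp\simeq h_k\Frnp$ and $h_k\cSp\simeq h_k\cFr$ that commute with the localization functors.
\end{thm}

\begin{cor}\label{cor:ultra}
For a non-principal ultrafilter $\cF$, the unrestricted ultraproducts $\prod_\cF\cSp$ and $\prod_\cF\cFr$ are equivalent as symmetric monoidal $\infty$-categories. The equivalence induces one as in \eqref{eq:bss}.
\end{cor}

\begin{thm}\label{thm:big}
Suppose that $\cSp$ and $\cFr$ are $k$-equivalent, or that $k\ge2$ and $\Spnp$ and $\Frnp$ are $k$-equivalent. Then $k\le\kappa(n,p)$. If $k$ is even or $n=1$, each of these two equivalences exists if and only if $k\le 2p-2-n^2-n$.
\end{thm}

A triangulated category is \emph{algebraic} if it is the homotopy category of a $\Z$-linear stable $\infty$-category.

\begin{thm}\label{thm:nomodel}
Let $p$ be any odd prime with $2p<n^2+n$.
\begin{enumerate}
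\item Some $E(n)_*E(n)$-comodule of finite length is not the $E(n)$-homology of any spectrum.
\item The triangulated categories $h_1\cSp$ and $h_1\Spnp$ are not algebraic.
\end{enumerate}
\end{thm}

For $p>n+1$ the equality $2p=n^2+n$ is impossible, and every comodule is realizable when $2p>n^2+n$ \cite[Section 2]{Pst}. So part (1) is optimal for these primes.

\begin{rem}
We leave two questions open. For $n\ge2$, we do not know whether the equivalence at the single value $k=\kappa(n,p)$ extends to non-compact objects. Also, we determine the symmetric monoidal range only to leading order in $n$. It can be strictly smaller than the range of Theorem~\ref{thm:sharp}; see \cite{Bar2} for the case $n=1$, $p=3$.
\end{rem}

\subsection{Guide to the proof and conventions}\label{ssec:conv}

The argument has three parts.
\begin{itemize}
\item Section~\ref{sec:def} contains the tools for constructing equivalences. The deformation theory is that of \cite{Pst,PV,Bar2}. We add a d\'evissage, which removes one obstruction whose ambient group need not vanish, and a coherence lemma, which saves one arity.
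\item Section~\ref{sec:traces} is algebraic. It shows that an obstruction class that fails to be $\Z$-linear is nonzero on some finite module, as soon as the homological dimension exceeds its degree.
\item Section~\ref{sec:proof} combines these. A $k$-equivalence allows one to realize modules together with $k+1$ commuting automorphisms, which raises the dimension from $n^2+n$ to $n^2+n+k+1$.
\end{itemize}

Write $q=2p-2$ and $d=n^2+n$. In a stable $\infty$-category $\Hom$ is the mapping spectrum, and for modules or comodules we write $\RHom$. Let $R=E_n^{h\F_p^\times}$. This is a Landweber exact $\bE_\infty$-ring with $R_*=R_0[w^{\pm1}]$, where $|w|=q$, $R_0=\bW[[u_1,\dots,u_{n-1}]]$, and $\bW=W(\F_{p^n})$. Let $\fm\subset R_0$ be the maximal ideal, and let $G$ be the extended Morava stabilizer group modulo $\F_p^\times$. The twisted group ring $\Lambda_*=R_*[[G]]$ is $\pi_*\End(R)$ \cite{Hov}. We put $\Lambda=\Lambda_0$, a Noetherian ring, and $L=\Lambda_q$. The following facts are standard.
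\begin{enumerate}
\item[(a)] The categories of comodules over $R_*R$, $E(n)_*E(n)$, and $(E_n)_*E_n$ are equivalent \cite{HS05} and have cohomological dimension $d$ \cite[Section 2]{Pst}. Both $\Spnp$ and $\Frnp$ have a comodule-valued homology theory $H_*$ with a convergent Adams spectral sequence \cite{PP}. In particular, a composite of $d+1$ maps that vanish on $H_*$ is null.
\item[(b)] Let $\cA$ be the category of comodules of finite length. It is the product of $q$ shifted copies of the category $\cA_0$ of finite discrete $\Lambda$-modules. $\Ext$ groups between objects of $\cA_0$ are the same in $\cA_0$, in comodules, and in $\Lambda$-modules, and there is a spectral sequence $H^i(G;\Ext^j_{R_0}(M,N))\Rightarrow\Ext^{i+j}(M,N)$. This is Morava's change of rings \cite{Mor}.
\item[(c)] The categories $\cSp^\omega\subset\Spnp$ and $\cFr^\omega\subset\Frnp$ consist of the dualizable $I_n$-torsion objects, that is, of the $X$ with $H_*X\in\cA$. See \cite[Section 8]{HS99} and \cite[Section 3]{BSS2}.
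\item[(d)] $G$ is an orientable Poincar\'e duality group of dimension $n^2$. So are the open normal subgroups $U_l=1+p^l\mathcal O$ for $l\ge1$, where $\mathcal O$ is the endomorphism ring of the Honda formal group. The ring $H^*(U_l;\F_p)$ is exterior on $n^2$ classes of degree one \cite{Laz}.
\end{enumerate}

\section{Deformation and d\'evissage}\label{sec:def}

\subsection{The context}

We work in graded spectra with the diagonal $t$-structure: an object is connective if its weight $j$ part is $j$-connective for all $j$. Let $\bS[\tau]$ and $\bS[\sigma]$ be the monoid algebras on generators of degree $0$ and of weights $-1$ and $-q$. Let $F^s$ be the commutative $\bS[\sigma]$-algebra whose weight $j$ part is $(R^{\otimes s+1})_{\ge j}$ for $q\mid j$ and zero otherwise. Then $F^s/\sigma$ is the discrete graded ring $\pi_*R^{\otimes s+1}$. For a connective commutative $\bS[\sigma]$-algebra $T$ augmented to $\bS$, put
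\[
\cE(T)=\Tot\Mod_{T\otimes_{\bS[\sigma]}F^\bullet}.
\]
Thus $\cE(\bS)$ is the derived category of comodules.

\begin{defn}
Let $\cM(T)\subset\cE(T)$ be the full suboperad on the connective objects $X$ for which $HX=\bS\otimes_TX$ is discrete. Let $\cM^f(T)$ be the full subcategory on those with $HX\in\cA$.
\end{defn}

Tensoring with the $1$-sphere in weight $1$ gives compatible autoequivalences of these categories, which we call the shift. We use the algebras
\[
T^{\tp}_m=\bS[\tau]/\tau^m\ \ (\sigma\mapsto\tau^q),\qquad
T^{\alg}_m=\bS[\tau]/\tau^m\ \ (\sigma\mapsto0),\qquad
T'=\bS[\sigma]/\sigma^2
\]
for $1\le m\le\infty$. They and all the maps between them come from graded pointed commutative monoids. Note that $T_q^{\tp}=T_q^{\alg}$. We write $T_m$ in statements that apply to both families. For a comodule $N$ let $N\sh{i}_t=N_{t+i}$, so that $N\sh q=R_q\otimes_{R_0}N$.

\begin{prop}\label{prop:gh}
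\leavevmode
\begin{enumerate}
\item There are equivalences of operads $\cM(T_\infty^{\tp})\simeq\Spnp$ and $\cM(T_\infty^{\alg})\simeq\Frnp$. They take $H$ to homology and the shift to suspension.
\item If $m+2>d$, then $\cM(T_\infty)\to\cM(T_m)$ is essentially surjective. If $q+2>d$, so is $\cM(T')\to\cM(\bS)$.
\item If $r\ge1$ and $k\le m-d-(r-1)n$, then $\cM(T_\infty)\to\cM(T_m)$ is an equivalence on the $(k-1)$-truncations of all multimapping spaces of arity at most $r$.
\item For $X,Y\in\cM(T')$ there is a natural fiber sequence
\[
\Sigma^q\RHom(HX,HY\sh q)\to\Hom(X,Y)\to\RHom(HX,HY).
\]
\end{enumerate}
\end{prop}

\begin{proof}
This is linear Goerss--Hopkins theory \cite{PV,Bar2}; we recall the arguments.

(1) By sparsity, $T_\infty^{\tp}\otimes F^s$ is the Whitehead tower of $R^{\otimes s+1}$, and $T_\infty^{\alg}\otimes F^s$ is that of the formal ring spectrum $H\pi_*R^{\otimes s+1}$. A connective filtered module with discrete reduction is the Whitehead tower of its colimit. Maps into it from a connective module are the same as maps of colimits. So the claim follows from descent along $R$ in $\Spnp$, and from the description $\Frnp\simeq\Tot\Mod_{H\pi_*R^{\otimes\bullet+1}}$ \cite{BSS1,Bar2}.

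(2) The algebras $T_i\otimes F^s$ form the Postnikov tower of $T_\infty\otimes F^s$. This is a tower of square-zero extensions, and $\cM(T_\infty)=\lim\cM(T_i)$. The obstruction to lifting $X\in\cM(T_i)$ one step lies in $\Ext^{i+2}(HX,HX\sh i)$. For $T'\to\bS$ it lies in $\Ext^{q+2}(HX,HX\sh q)$.

(3) The fiber of the map on $\Hom(X_1\otimes\dots\otimes X_r,Y)$ has a complete filtration with graded pieces
\[
\Sigma^i\RHom(HX_1\otimes^{\mathbb L}\dots\otimes^{\mathbb L}HX_r,HY\sh i),\qquad i\ge m.
\]
As $R_*$ has graded global dimension $n$, the tensor product lies in degrees $[0,(r-1)n]$. Hence the $i$th piece is $(i-d-(r-1)n)$-connective. The same bound holds in lower arities, including zero.

(4) Tensor $Y$ with the cofiber sequence $\sigma\cdot\bS\to T'\to\bS$.
\end{proof}

\subsection{The top obstruction}

For $M,N\in\cA$ put $W(M,N)=\Ext^d(M,N\sh q)$. Let $0=M_0\subset M_1\subset\cdots$ denote the socle filtration of $M$.

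\begin{lem}\label{lem:serre}
\leavevmode
\begin{enumerate}
\item The map $W(M/M_i,N_i)\to W(M,N)$ is zero for all $i$.
\item If $n\ge2$ and $S$ is simple, then $W(S,S)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
We may work in $\cA_0$. By (b) and (d), $W(M,N)=\Ext^n_{R_0}(M,R_q\otimes N)_G$. By local duality its Pontryagin dual is naturally $\Hom_\Lambda(N,\omega\otimes M)$, where $\omega$ is the invertible equivariant $R_0$-module dual to $H^n_\fm(R_q)$. Every map $N\to\omega\otimes M$ sends $N_i$ into $\omega\otimes M_i$. This proves (1).

A simple module $S$ is one-dimensional over $\F_{p^n}$, so
\[
\Ext^n_{R_0}(S,R_q\otimes S)\cong\det(\fm/\fm^2)^{-1}\otimes R_q/\fm .
\]
An element $\zeta\in\F_{p^n}^\times$ multiplies $u_i$ by $\zeta^{p^i-1}$ and $w$ by $\zeta^{1-p}$. It therefore acts on this line by $\zeta^{-e}$, where $e=p-1+\sum_{i=1}^{n-1}(p^i-1)$. For $n\ge2$ we have $0<e<p^n-1$, so the coinvariants vanish.
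\end{proof}

Write $\tA=\cM^f(T')$. The next result improves the Bousfield splitting of \cite{Bou,Pst} by one level on finite length comodules. Its proof is modeled on d\'evissage for $\THH$ \cite{Dun}.

\begin{prop}\label{prop:section}
Let $n\ge2$ and $k=q+1-d\ge1$. Then $H\colon h_k\tA\to\cA$ has a section that commutes with the shift.
\end{prop}

\begin{proof}
Call a functor to $\cA$ an \emph{extension with kernel $W'$} if it is essentially surjective and, on mapping spaces, its fibers over $\Hom(M,N)$ are Eilenberg--Mac Lane spaces $K(W'(M,N),k-1)$. For $k=1$ these are torsors. An extension with zero kernel is an equivalence. By Proposition~\ref{prop:gh}(2) and (4), $h_k\tA$ is an extension with kernel $W$.

By Lemma~\ref{lem:serre}(2), $H$ is an equivalence over the subcategory of sums of a fixed simple object. Adding up the inverses gives a section $s_0$ over the semisimple subcategory $\cA^{\mathrm{ss}}$.

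Let $\cG$ be the $\infty$-category of sequences $0=X_0\to X_1\to\cdots$ in $\tA$ that $H$ takes to the socle filtration of some $M\in\cA$. Every $M$ occurs, with $\gr_iX=s_0(\gr_iM)$. Indeed, the extension class $\gr_iM\to\Sigma M_{i-1}$ lifts to a map $s_0(\gr_iM)\to\Sigma X_{i-1}$ by Proposition~\ref{prop:gh}(4), and we let $X_i$ be its fiber.

Write $\RHom_{\fil}$ for derived maps of sequences. The spectrum $\RHom_{\fil}(M_\bullet,N_\bullet)$ has a finite filtration with graded pieces $\RHom(\gr_iM,N_i)$, so it lies in degrees $[-d,0]$. Its $\pi_0$ is $\Hom(M,N)$, since all maps preserve the socle filtration. Hence $h_k\cG\to\cA$ is an extension with kernel $W_{\fil}=\pi_{-d}\RHom_{\fil}(M_\bullet,N_\bullet\sh q)$. There is an exact sequence
\[
\pi_{-d}\RHom_{\fil}(M_\bullet,N_{\bullet-1}\sh q)\to W_{\fil}\to\prod_iW(\gr_iM,\gr_iN)\to0 .
\]
Let $W'$ be the kernel of the surjection. The group on the left is filtered by quotients of the groups $W(\gr_{i+1}M,N_i)$, and $W(M/M_i,N_i)$ surjects onto $W(\gr_{i+1}M,N_i)$ because $\Ext^{d+1}=0$. So $W'$ is generated by the images of the $W(M/M_i,N_i)$. By Lemma~\ref{lem:serre}(1), the forgetful map $W'\to W(M,N)$ is zero.

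Let $\cG'$ be the pullback of $\gr\colon h_k\cG\to\prod_i(h_k\tA)|_{\cA^{\mathrm{ss}}}$ along $\prod_is_0$. It is an extension of $\cA$ with kernel $W'$. The functor $\cG'\to h_k\tA$ sending $X_\bullet$ to $\colim X_i$ lies over $\cA$ and is zero on kernels. Factor it on mapping spaces by the Moore--Postnikov factorization which, on fibers, passes through the image of $W'\to W$. That factorization preserves products, so it factors the functor through an extension of $\cA$ with zero kernel. This gives the section. Each step commutes with the shift.
\end{proof}

\subsection{Coherence in low arity}

Barkan \cite{Bar1} shows that a symmetric monoidal structure on a $k$-category can be specified in arities at most $k+3$. To compare two given structures, one arity less is enough. Such an improvement is anticipated in \cite{Bar2}, which obtains the resulting bound for $k=1$.

\begin{lem}\label{lem:arity}
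Let $t\ge0$, and let $Y$ be a commutative monoid in spaces, viewed as a functor on $\Fin_*$, whose underlying space $Y_1$ is $t$-truncated. Then $Y$ is right Kan extended from $\Fin_*^{\le t+2}$.
\end{lem}

\begin{proof}
Fix $r\ge t+3$. Let $\Pi$ be the poset of proper quotients of $\{0,\dots,r\}$, that is, of its non-discrete partitions ordered from fine to coarse. Taking images shows that $\Pi$ is initial among all maps to smaller pointed sets. By induction on $r$, it suffices to show that $Y_1^r\to\lim_\Pi Y$ is an equivalence.

The space $Y(\pi)$ is a product of copies of $Y_1$ indexed by the blocks of $\pi$ not containing $0$. Merging all blocks of size greater than $s$ into the block of $0$ defines a diagram $Y^{(s)}$ on $\Pi$, and we get a tower $Y=Y^{(r)}\to\dots\to Y^{(0)}=*$. A fiber of $\lim Y^{(s)}\to\lim Y^{(s-1)}$ has the form $\prod_b\lim Z_b$. Here $b$ runs over the $s$-element subsets of $\{1,\dots,r\}$, and $Z_b(\pi)$ is $Y_1$ if $b$ is a block of $\pi$ and a point otherwise.

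The diagram $Z_b$ is right Kan extended from the partitions in which $b$ is a union of blocks, and these have a greatest element. Let $\Pi_b^\circ$ be the subposet where $b$ is a union of at least two blocks. Then $\lim Z_b$ is a fiber of the diagonal $Y_1\to\Map(|\Pi_b^\circ|,Y_1)$.

If $s=1$, then $\Pi_b^\circ$ is empty, so $\lim Y^{(1)}=Y_1^r$. If $1<s<r$, then $\Pi_b^\circ$ is contractible: first merge the complement of $b$ into one block, then split $b$ into points. Thus $Y_1^r\to\lim Y^{(r-1)}$ is an equivalence. If $s=r$, then $|\Pi_b^\circ|$ is the partition complex, a wedge of $(r-3)$-spheres. It is $(t-1)$-connected, so the diagonal is a monomorphism. Hence $\lim Y^{(r)}\to\lim Y^{(r-1)}$ is a monomorphism. It has a section through $Y_1^r$, so it is an equivalence.
\end{proof}

\section{Traces}\label{sec:traces}

In this section $p$ is any odd prime and $\Z$ stands for $\Z_{(p)}$. For an object $Y$ of a $\Z$-linear stable $\infty$-category, $Y/p$ is the derived quotient $Y\otimes_\Z\F_p$ and $\beta\colon Y/p\to\Sigma Y$ is the boundary. We use the following theorem of B\"okstedt; see \cite{Bok} for the groups and \cite{Rog} for the trace.

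\begin{thm}[B\"okstedt]\label{thm:bok}
In degrees $0<i\le2p$, the only nonzero group $\THH_i(\Z)$ is $\THH_{2p-1}(\Z)=\Z/p$. The Dennis trace $K_{2p-1}(\Z)\to\THH_{2p-1}(\Z)$ is surjective.
\end{thm}

Fix a generator $\lambda\in\THH_{2p-1}(\Z)$, and let $\mu\in\pi_{2p}(\THH(\Z)/p)$ be the class with $\beta\mu=\lambda$. If $Y$ is a $\THH(\Z)$-module, then $z\mapsto\beta(\mu z)$ is a natural operation $\pi_i(Y/p)\to\pi_{i+2p-1}Y$. On reductions of integral classes it is multiplication by $\lambda$.

\subsection{Traces of finite modules}

A map $f\colon X\to\Sigma^jX$ in a small stable $\infty$-category $\cC$ has a trace $[f]\in\THH_{-j}(\cC)$. Let $P=\Z[x_1,\dots,x_{D-1}]$ and $\fn=(p,x_1,\dots,x_{D-1})$, and let $\cP$ be the category of perfect $P$-complexes supported at $\fn$.

\begin{prop}\label{prop:trace}
Suppose $j=D-2p\ge1$, and let $z\in\pi_{1-D}(\THH(\cP)/p)$. Then there are a finite $P$-module $M$ supported at $\fn$ and a class $f\in\Ext^j_P(M,M)$ with $[f]=\beta(\mu z)$.
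\end{prop}

The use of a square-zero extension below follows Dundas and McCarthy \cite{DM}. The passage from complexes to modules adapts a familiar argument for $K$-theory with supports; compare \cite{RS}.

\begin{proof}
Let $\Z[\epsilon]=\Z\oplus\Sigma^{j-1}\Z$ be the trivial square-zero extension, which is connective since $j\ge1$. For a $\Z$-linear $\cC$, put $\cC[\epsilon]=\cC\otimes_\Z\Perf(\Z[\epsilon])$ and let $\rho\colon\cC[\epsilon]\to\cC$ be the reduction. Let $K^\epsilon(\cC)$ be the fiber of $\rho$ on nonconnective $K$-theory. The boundary map $\Z\to\Sigma^j\Z$ of $\Z[\epsilon]$-modules gives a $\Z$-linear transformation $\delta\colon\rho\to\Sigma^j\rho$. Together with the Dennis trace, it induces a natural $K(\Z)$-linear map
\[
t\colon K^\epsilon(\cC)\to\THH(\cC[\epsilon])\to\Sigma^j\THH(\cC)
\]
of localizing invariants \cite{BGT1,BGT2}. Every class in $K_0(\cC[\epsilon])$ is that of an object $X$, and its image in $\THH_{-j}(\cC)$ is $[\delta_X]$. So the image of $\pi_0t$ consists of traces.

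\emph{A universal class.} The unit $1+s\epsilon\in\pi_{j-1}GL_1(\Z[s][\epsilon])$ defines a class in $K^\epsilon_j(\Z[s])$. On the corresponding family of rank one modules over $S^j$, the functor $\rho$ is constant, and $\delta$ is the element $\pm s$ of $\pi_j\Map_{\Z[s]}(\Z[s],\Sigma^j\Z[s])$. So $t$ sends this class to $\pm s\in\THH_0(\Z[s])$. Multiply it by a lift of $\pm\lambda$ to $K_{2p-1}(\Z)$. Since $j+2p-1=D-1$, we obtain $y_0\in K^\epsilon_{D-1}(\Z[s])$ with $t(y_0)=\lambda s$.

By Goodwillie's theorem \cite{Goo,DGM}, the relative $K$-theory of a nilpotent extension of connective $\Q$-algebras is its relative negative cyclic homology. So $K_{2p-1}(\Z)$ acts on $K^\epsilon_*(\Q[s])$ through $HC^-_{2p-1}(\Q)=0$, and $y_0$ dies after inverting $p$ in the ring. It therefore lifts to $y\in K^\epsilon_{D-1}(\cC_0)$, where $\cC_0$ is the category of $p$-power torsion perfect $\Z[s]$-complexes. The map $\THH(\cC_0)\to\THH(\Z[s])$ is an equivalence modulo $p$. It is injective on $\pi_{2p-1}$, because $\THH_{2p}(\Q[s])=0$. Hence $t(y)=\beta(\mu s)$.

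\emph{Localization.} For $0\le c\le D-1$ let $P_c=P[x_{c+1}^{-1},\dots,x_{D-1}^{-1}]$. Let $\cP^c$ be the category of perfect $P_c$-complexes supported on $(p,x_1,\dots,x_c)$, so that $\cP^{D-1}=\cP$. Inverting $x_c$ gives localization sequences
\[
\cP^c\to\Perf_{(p,x_1,\dots,x_{c-1})}(P_c)\to\cP^{c-1}.
\]
For any localizing invariant $E$, their boundary maps compose to $\partial\colon E(\cP^0)\to\Sigma^{D-1}E(\cP)$. Now $\THH$ with supports is the local cohomology of $\THH$. So on $\pi_0(\THH/p)$, the map $\partial$ is the \v{C}ech surjection
\[
P_0/p\to H^{D-1}_{(x_1,\dots,x_{D-1})}(P/p)=\pi_{1-D}(\THH(\cP)/p).
\]
Choose $b\in P_0$ mapping to $z$, and let $y_b\in K^\epsilon_{D-1}(\cP^0)$ be the image of $y$ under $s\mapsto b$. Then $\partial y_b\in K_0^\epsilon(\cP)$ and $t(\partial y_b)=\pm\beta(\mu z)$. Thus $\beta(\mu z)=[f]$ for some $f\colon C\to\Sigma^jC$ in $\cP$.

\emph{From complexes to modules.} Suppose $C$ lies in degrees $[a,a']$ with $a<a'$. For $Y\in\cP$ we have $\colim_N[\Sigma^aP/\fn^N,Y]=\pi_aY$, and $\pi_a\Sigma^jC=0$. So there is a map $\Sigma^a(P/\fn^N)^r\to C$ that is onto on $\pi_a$ and whose composite with $f$ is null. Its cofiber $u\colon C\to C'$ lies in degrees $[a+1,a']$, and $f=f'u$ for some $f'$. By the trace property, $[f]=[\Sigma^ju\circ f']$, so we may replace $C$ by $C'$. After finitely many steps $C$ is a shifted module. Shifting changes a trace by at most a sign, which we absorb into $f$.
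\end{proof}

\subsection{The symbol of an obstruction class}

Let $A$ be a discrete $\Z$-algebra. Let $L_A$ be a discrete $p$-torsion-free bimodule, flat as a right module, and write $LX=L_A\otimes_AX$. Let $\theta\colon A\to\Sigma^{2p}L_A$ be a map of bimodules \emph{in spectra}. It gives a natural transformation $\theta_X\colon X\to\Sigma^{2p}LX$ on the derived category of $A$, which need not be $\Z$-linear.

Put $V_X=\RHom_A(X,LX)$. Restricting $\theta$ along the functor $-\otimes_\Z X$ from $\Perf(\Z)$ gives a map $\Z\to\Sigma^{2p}V_X$ of $\Z\otimes_\bS\Z$-modules. The action on $V_X$ factors through $\Z$, so this map is adjoint to a $\Z$-linear map $\vartheta_X\colon\THH(\Z)\to\Sigma^{2p}V_X$.

\begin{defn}
Let $v_X=\vartheta_X(\mu)\in[X,LX/p]$. The \emph{symbol} of $\theta$ is $v(\theta)=v_A\in L_A/p$.
\end{defn}

\begin{lem}\label{lem:symbol}
\leavevmode
\begin{enumerate}
\item The symbol is additive in $\theta$. It vanishes if and only if the restriction $\Z\to\Sigma^{2p}L_A$ of $\theta$ is null as a map of $\Z$-bimodules.
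\item The symbol commutes with $A$. For discrete $X$, the map $v_X$ induces $x\mapsto v(\theta)\otimes x$ on $\pi_0$.
\item Regard $g\in\pi_i(\End(X)/p)$ as a map $X/p\to\Sigma^{1-i}X$. The composite
\[
\THH(\Z)\otimes_\Z\End(X)=\THH(\Z;\End(X))\xrightarrow{\theta}\THH(\Z;\Sigma^{2p}V_X)\to\Sigma^{2p}V_X
\]
with the augmentation sends $\beta(\mu\otimes g)$ to $\pm Lg\circ v_X$.
\end{enumerate}
\end{lem}

\begin{proof}
By Theorem~\ref{thm:bok}, evaluation on $\mu$ identifies $[\THH(\Z),\Sigma^{2p}L_A]_\Z=\Ext(\Z/p,L_A)$ with $L_A/p$. This gives (1). The map $v_X$ is natural in $X$, and applying this to maps $A\to A$ and $A\to X$ gives (2).

In (3), the bimodule map $h\mapsto Lh\circ\theta_X$ is obtained by tensoring $\Z\to\Sigma^{2p}V_X$ with $\End(X)$ and composing. So the displayed composite is $\vartheta_X\otimes1$ followed by composition. It remains to note that the self-duality of $\F_p$, by which we regard $g$ as a map out of $X/p$, is the pairing $\F_p\otimes_\Z\F_p\to\F_p\xrightarrow{\beta}\Sigma\Z$.
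\end{proof}

\subsection{Nonvanishing on finite Morava modules}

A bimodule map $\theta\colon\Lambda\to\Sigma^{2p}L$ extends to $\Lambda[\mathbf Z^a]$ by tensoring with $\bS[\mathbf Z^a]$. Here $\mathbf Z^a$ is the free abelian group of rank $a\ge0$.

\begin{thm}\label{thm:nonzero}
Suppose that $v(\theta)\ne0$ and $d+a>2p$. Then there is a finite $\Lambda[\mathbf Z^a]$-module $M$ such that $\theta_M\in\Ext^{2p}_{\Lambda[\mathbf Z^a]}(M,LM)$ is nonzero.
\end{thm}

\begin{proof}
The idea is that $R_0[[U_l]][\mathbf Z^a]$ agrees with a commutative regular ring to high order when $l$ is large.

\emph{Step 1: the symbol on small cosets.} View $v=v(\theta)$ as a measure on $G$ with values in $R_q/p$. Take $e$ maximal such that all its values lie in $\fm^{e-1}(R_q/p)$, and let $v'\neq0$ be its reduction modulo $\fm^e$. By finite additivity and compactness, there is $c\in G$ with $v'(U_lc)\ne0$ for all large $l$.

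We show that $c$ is central by a counting argument, as in \cite{Ard}. By Lemma~\ref{lem:symbol}(2), $v'$ is invariant under conjugation by $U_l$ for large $l$. If $U_l$ had no fixed point on $U_lc$, it would have none on some finite quotient $U_lc/U_{l'}$. All orbits there would have size divisible by $p$, which forces $v'(U_lc)=0$. So $U_lc$ meets the centralizer of $U_l$, which is the image of $\Z_p^\times$. This image is closed, so it contains $c$. Thus $c$ is a central unit of $\Lambda$.

Put $J=(p,u_1^e,\dots,u_{n-1}^e)$. As $R_q/J$ is finite, there is a nonzero $\bar v\in R_q/J$ such that
\begin{equation}\label{eq:mass}
v(U_lc)\equiv\bar v \pmod J\quad\text{for infinitely many }l.
\end{equation}

\emph{Step 2: a trace identity at finite level.} Let $D=d+a$ and $j=D-2p\ge1$. Consider the regular sequence
\[
(y_0,\dots,y_{D-1})=(p,x_1^e,\dots,x_{n-1}^e,x_n,\dots,x_{D-1})
\]
in $P$, with quotient $Z$. Let $\eta_i\in\Ext^1(Z,Z)$ be the class of $P/(y_0,\dots,y_i^2,\dots,y_{D-1})$, and put $\eta=\eta_0\cdots\eta_{D-1}$. Let $g\in\pi_{1-D}(\End(Z)/p)$ be the composite
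\[
Z/p\to\pi_0(Z/p)=Z\xrightarrow{\ \eta\ }\Sigma^DZ .
\]
Proposition~\ref{prop:trace} provides a finite module $M'$ and $f\in\Ext^j(M',M')$ with
\begin{equation}\label{eq:identity}
[f]=\beta(\mu[g]).
\end{equation}
Let $\cP_N$ be the bounded derived category of finite $P/\fn^N$-modules. By the Artin--Rees lemma, $\cP=\colim_N\cP_N$. Since $\THH$ preserves filtered colimits, we can fix $N$ such that $f$ and the extensions $\eta_i$ are defined in $\cP_N$, and \eqref{eq:identity} holds in $\THH_{-j}(\cP_N)$.

\emph{Step 3: transport to the stabilizer group.} Let $Q$ be the finite submodule of $H^n_\fm(R_q)$ killed by $\fm^N$. Choose $l\ge N$ satisfying \eqref{eq:mass}, and so large that $U=U_l$ acts trivially on $R_*/\fm^N$ and on $Q$. Put
\[
\Gamma=U\times\mathbf Z^a,\qquad m=n^2+a,\qquad A=R_0[[U]][\mathbf Z^a],\qquad L_A=R_q[[U]][\mathbf Z^a].
\]
The group $\Gamma$ surjects onto $U_l/U_{2l}\times(\Z/p^l)^a\cong(\Z/p^l)^m$, and $(1+x_i)^{p^l}=1$ in $P/\fn^N$. Send $u_i$ to $x_i$, and send the $m$ generators of this quotient to $1+x_n,\dots,1+x_{D-1}$. This defines a ring map $A\to\bW\otimes P/\fn^N$, and hence an exact $\Z$-linear functor $\iota=\bW\otimes-$ from $\cP_N$ to the derived category of $A$.

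The map $L\to R_q[[U]]$ given by $x\mapsto(xc^{-1})|_U$ is a map of $R_0[[U]]$-bimodules. Composing it with the restriction of $\theta$ gives $\theta'\colon A\to\Sigma^{2p}L_A$. For an $A$-module $X$, the map $\theta'_X$ factors through the value of $\theta$ on the induced module $\Lambda\otimes_{R_0[[U]]}X$. So it suffices to prove that $\theta'_{\iota M'}\ne0$. By \eqref{eq:mass}, the symbol of $\theta'$ acts on $\iota Z=R_0/J$ as multiplication by $\bar v$.

\emph{Step 4: the pairing.} Consider the $\cP_N$-bimodule $V(X,Y)=\RHom_A(\iota X,L\iota Y)$. For modules $X$ and $Y$ it is $(-D)$-connective, with
\[
\pi_{-D}V(X,Y)=H^m\bigl(\Gamma;\Ext^n_{R_0}(\iota X,R_q\otimes\iota Y)\bigr).
\]
The complex $\iota X$ is perfect over $R_0$ and supported at $\fm$, so it has an equivariant trace map $\Ext^n_{R_0}(\iota X,R_q\otimes\iota X)\to H^n_\fm(R_q)$. Its image lies in $Q$. We obtain maps
\[
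\Tr\colon\pi_{-D}V(X,X)\to H^m(\Gamma;Q)\cong Q
\]
that satisfy the trace identity with respect to module maps.

The spectrum $\THH(\cP_N;V)$ is the cyclic bar construction, with coefficients in $V$, of the additive category of finite $P/\fn^N$-modules. Indeed, $\cP_N$ is a Verdier quotient of the stable envelope of that category, and neither operation changes the coend of $V$. So $\THH(\cP_N;V)$ is $(-D)$-connective, and $\Tr$ descends to its bottom homotopy group. Let $\phi$ be the composite
\[
\THH_{-j}(\cP_N)\xrightarrow{\ \theta'\ }\THH_{-D}(\cP_N;V)\xrightarrow{\ \Tr\ }Q .
\]

Apply $\phi$ to \eqref{eq:identity}. The left side gives $\Tr(L\iota f\circ\theta'_{\iota M'})$. The right side comes from $\THH(\Z;\End(Z))$, and the augmentation $\THH(\Z;V(Z,Z))\to V(Z,Z)$ is an isomorphism on $\pi_{-D}$. By Lemma~\ref{lem:symbol}(3) and (2), we conclude that
\[
\Tr(L\iota f\circ\theta'_{\iota M'})=\pm\Tr(L\iota g\circ v_{\iota Z})=\pm\Tr(L\iota\eta\circ\bar v).
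\]
The classes $\iota\eta_i$ with $i<n$ restrict to the Koszul generators of $\Ext^1_{R_0}(R_0/J,R_0/J)$. Those with $i\ge n$ come from a basis $\xi_1,\dots,\xi_m$ of $H^1(\Gamma;\F_p)$. Up to sign, the last expression is therefore the image of the fundamental class $\xi_1\cdots\xi_m\in H^m(\Gamma;\F_p)$ under the map $\F_p\to Q$ given by the fraction $\bar v/(pu_1^e\cdots u_{n-1}^e)$. This fraction is nonzero because $\bar v\ne0$ in $R_q/J$. Hence $\theta'_{\iota M'}\ne0$.
\end{proof}

\section{The proofs of the main theorems}\label{sec:proof}

\subsection{Constructing the equivalences: Patching and coherence}

\begin{proof}[Proof of sufficiency in Theorem~\ref{thm:sharp}]
We may assume $k=\kappa(n,p)$. If $n=1$, then $k=q-d$, and Proposition~\ref{prop:gh} identifies both homotopy $k$-categories with $h_k\cM^f(T_q)$. This case is contained in \cite{Aam}.

Let $n\ge2$, so that $k=q+1-d$. By Proposition~\ref{prop:gh}, we have to compare $h_k\cM^f(T^{\tp}_{q+1})$ with $h_k\cM^f(T^{\alg}_{q+1})$. The algebra
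\[
T''=\bS[\sigma,\tau]/(\sigma^2,\sigma\tau,\tau^{q+1})
\]
maps to $T'$, to $T^{\tp}_{q+1}$, and to $T^{\alg}_{q+1}$. For both choices of $T_{q+1}$, the map $T''\to T_{q+1}\times_\bS T'$ is an equivalence, because the fibers of $T''\to T'$ and of $T_{q+1}\to\bS$ are both spanned by $\tau,\dots,\tau^q$. Connective modules patch along pullbacks of $\pi_0$-surjections of connective rings \cite[Theorem 16.2.0.2]{SAG}, and the proof is the same for graded rings. Applying this in each cosimplicial degree gives equivalences
\[
\cM^f(T^{\tp}_{q+1})\times_\cA\tA\ \simeq\ \cM^f(T'')\ \simeq\ \cM^f(T^{\alg}_{q+1})\times_\cA\tA
\]
over $\tA$. Since $\cA$ is a $1$-category, $h_k$ commutes with these fiber products. Pulling back along the section $\cA\to h_k\tA$ of Proposition~\ref{prop:section} gives the equivalence, and it commutes with the shift.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monoidal}]
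We follow the strategy of \cite{Bar2}. The hypothesis says that $k\le q-d-(k+1)n$. By Proposition~\ref{prop:gh}, the maps of operads
\[
\Spnp^\otimes\to\cM(T_q)^\otimes\leftarrow\Frnp^\otimes
\]
become equivalences after restricting to $\Fin_*^{\le k+2}$ and applying $h_k$. So the commutative monoids $h_k\Spnp$ and $h_k\Frnp$ have equivalent restrictions to $\Fin_*^{\le k+2}$. The space of functors into a $k$-category is $k$-truncated. By Lemma~\ref{lem:arity} and the Yoneda lemma, both monoids are right Kan extended from these restrictions. This gives a symmetric monoidal $k$-equivalence that preserves homology.

It sends $\uP(R_*/I_n)$ to a nonzero object of $\cSp^\omega$, and localization at such an object is $K(n)$-localization \cite{HS99}. The acyclic objects, and then the local objects, are determined by the tensor product on the homotopy category. So the equivalence restricts to the full suboperads of local objects, which are the symmetric monoidal categories $h_k\cFr$ and $h_k\cSp$. It commutes with the inclusions, and hence with their left adjoints.
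\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ultra}]
Apply Theorem~\ref{thm:monoidal} with $k=k(p)$ tending to infinity. Homotopy groups of mapping spaces commute with ultraproducts, so $\prod_\cF\cC_p\to\prod_\cF h_{k(p)}\cC_p$ is an equivalence for any $\infty$-categories $\cC_p$. This proves the first claim. The equivalence preserves the ultraproducts of the compact objects and of the invertible objects. The $\Pic$-generated protoproduct is the ind-completion of the intersection of the former with the thick subcategory generated by the latter \cite[Section 4.1]{BSS2}. So it is preserved too, with its tensor product and hence its unit.
\end{proof}

\subsection{Reduction to algebra: The first $k$-invariant}

In this subsection $p$ is any odd prime. Let $B$ be an $\bE_1$-ring with $\pi_*B\cong\Lambda_*$, and let $b=B_{\ge0}$. The cofiber of $\Lambda\to\Lambda\otimes_b\Lambda$ is $\Sigma\Lambda\otimes_bb_{\ge1}$, whose bottom homotopy group is $L$ in degree $q+1$. So $\mathsf N=(\Lambda\otimes_b\Lambda)_{\le q+1}$ fits in a fiber sequence of bimodules
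\[
\Sigma^{q+1}L\to\mathsf N\to\Lambda\xrightarrow{\ \theta^B\ }\Sigma^{2p}L .
\]
The class $\theta^B$ is a form of the universal Toda bracket, and parts (1) and (3) below are versions of results in \cite{BKS,Sagave}. Let $v_1$ generate $\pi_q(\bS/p)$.

\begin{lem}\label{lem:kinv}
\leavevmode
\begin{enumerate}
\item Let $M$ be a $\Lambda[\mathbf Z^a]$-module. If some $B[\mathbf Z^a]$-module $Y$ has $\pi_*Y\cong\Lambda_*\otimes_\Lambda M$, then $\theta^B_M=0$.
\item If $v_1\ne0$ in $\pi_q(B/p)$, then $v(\theta^B)\ne0$. If $B$ is a $\Z$-algebra, then $v(\theta^B)=0$.
\item For a finitely generated $\Lambda$-module $M$, the class $\theta^B_M$ is determined by the triangulated category $h_1\Perf(B)$ and its object $B$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The K\"unneth spectral sequence gives $\Lambda\otimes_bY_{\ge0}\simeq M$. So $\Lambda\otimes_bY_{\ge0}\to\Lambda\otimes_bM\to\mathsf N\otimes_\Lambda M$ is an equivariant section of $\mathsf N\otimes_\Lambda M\to M$.

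(2) We work $p$-locally. By Lemma~\ref{lem:symbol}(1), the symbol vanishes exactly when $\Z\to\Lambda$ lifts to a map of $\Z$-bimodules $\Z\to\mathsf N$. If $B$ is a $\Z$-algebra, then $\Z\otimes_\Z\Z\to\Lambda\otimes_b\Lambda$ gives such a lift. In general, if a lift exists, the natural map $\Z\otimes_\bS\Z\to\mathsf N$ factors through $\Z$, so it is zero on $\pi_{q+1}(-/p)$. But on this group it is the map
\[
\pi_q(\Z\otimes\bS_{\ge1}/p)\to\pi_q(\Lambda\otimes_bb_{\ge1}/p)=L/p,
\]
which sends $1\otimes v_1$ to the image of $v_1$.

(3) Let $F_\bullet\to M$ be a resolution by finitely generated free modules, and let $\Omega=\ker(F_q\to F_{q-1})$. Write $BF_i$ for the free $B$-module on a basis of $F_i$. Put $Y_0=BF_0$. For $1\le i\le q$, let $Y_i$ be the cone of a map $\Sigma^{i-1}BF_i\to Y_{i-1}$ whose projection to the top cells is the differential. Inductively, $Y_i=B\otimes_by_i$ for a cell $b$-module $y_i$ with $\Lambda\otimes_by_i=F_{\le i}$ and $\pi_iy_i=\pi_iY_i$. The next attaching map exists because $\pi_iy_i=H_i(F_{\le i})$ for $i<q$. For $i=q$ we get instead an extension
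\begin{equation}\label{eq:ext}
0\to L\otimes_\Lambda M\to\pi_qY_q\to\Omega\to0 ,
\end{equation}
whose maps are multiplication and projection to the top cells. It has been constructed inside the triangulated category.

The fiber of $y_q\to M$ is $q$-connective with bottom group $\pi_qY_q$. So the same holds for the fiber of $F_{\le q}=\Lambda\otimes_by_q\to\mathsf N\otimes_\Lambda M$. On fibers over $M$, the latter map thus induces a map $\Sigma^q\Omega\to\Sigma^{q+1}L\otimes_\Lambda M$ classifying \eqref{eq:ext}. Hence, up to a universal sign, $\theta^B_M$ is the class of \eqref{eq:ext} in $\Ext^1(\Omega,LM)=\Ext^{2p}(M,LM)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nomodel}]
Let $B=\End(R)$. Since $v_1\ne0$ in $R_q/p$, we have $v(\theta^B)\ne0$. Theorem~\ref{thm:nonzero} with $a=0$ gives a finite module $M$ with $\theta^B_M\ne0$. If the corresponding comodule were $R_*X$, then the $B$-module $R\otimes X$ would contradict Lemma~\ref{lem:kinv}(1). This proves (1).

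For (2), suppose that one of the two categories is exactly equivalent to the homotopy category of a $\Z$-linear one. The image of $R$ then has an endomorphism $\Z$-algebra $B'$ with $\pi_*B'\cong\Lambda_*$. Restricting to the thick subcategory generated by $R$ gives an exact equivalence $h_1\Perf(B)\simeq h_1\Perf(B')$ taking $B$ to $B'$. By Lemma~\ref{lem:kinv}, the class $\theta^B-\theta^{B'}$ has nonzero symbol and vanishes on every finite module. This contradicts Theorem~\ref{thm:nonzero}.
\end{proof}

\subsection{Finishing the proof: Families over tori}

We return to $p>n+1$. The next result includes the necessity in Theorem~\ref{thm:sharp}. It does not assume that the equivalence preserves homology.

\begin{prop}\label{prop:necessary}
Let $\cC$ be a stable $\infty$-category containing $\cSp^\omega$ as a full stable subcategory. If there is a $k$-equivalence $\Phi\colon h_k\cFr^\omega\to h_k\cC$, then $k\le\kappa(n,p)$.
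\end{prop}

\begin{proof}
We first transport the homology theory to $\cC$. Write $\Lambda$ as the limit of a tower of finite quotients $\Lambda^{(i)}$. This tower is pro-projective in $\cA_0$, so the Adams spectral sequence gives $\colim_i[\uP\Lambda^{(i)},X]_*=H_*X$ for $X\in\cFr^\omega$. Lift the tower $\Phi\uP\Lambda^{(i)}$ to a tower $Z_i$ in $\cC$, and define
\[
\mathbf H=\colim_i\Hom(Z_i,-)\colon\cC\to\mathrm{Sp},\qquad B=\End(\mathbf H)=\lim_i\mathbf H(Z_i).
\]
Then $\pi_*\mathbf H\Phi\cong H_*$. The groups $\pi_t\mathbf H(Z_i)$ are finite, so there is no $\lim^1$ term, and $\pi_*B$ is the ring $\Lambda_*$ of stable operations on $H_*$. The functor $\mathbf H$ takes values in $B$-modules.

Next we show that $v_1\ne0$ in $\pi_q(B/p)$. Suppose otherwise, and let $\alpha$ be the Adams self-map of $\bS/p$. Since $\pi_{q+1}(B/p)=0$, the map $\alpha\otimes B$ of right $B$-modules is null. So $\mathbf H(\alpha\otimes X)$ is null for every $X\in\cC$. Applying fact (a) in $\cFr^\omega$, we find that $\alpha^{d+1}\otimes X=0$ for every $X$. This fails for the localization of a generalized Moore spectrum $X$ of type $n$ with $v_1^{d+1}\ne0$ on $(R_*X)/p$. By Lemma~\ref{lem:kinv}(2), it follows that $v(\theta^B)\ne0$.

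Now let $M$ be a finite $\Lambda[\mathbf Z^{k+1}]$-module. Then $\Phi\uP M$ defines a map from the torus $B\mathbf Z^{k+1}$ to the maximal subgroupoid of $h_k\cC$. This subgroupoid is the $k$-truncation of the space $\cC^\simeq$. The torus has dimension $k+1$, so the map lifts to $\cC^\simeq$. Applying $\mathbf H$ gives a $B[\mathbf Z^{k+1}]$-module with homotopy $\Lambda_*\otimes_\Lambda M$. By Lemma~\ref{lem:kinv}(1), $\theta^B_M=0$ for all such $M$. Theorem~\ref{thm:nonzero} now gives $d+k+1\le2p$, which is the claim for $n\ge2$.

Finally, let $n=1$ and suppose that $k\ge2p-3=q-1$. Then $k\ge2$, so $\Phi$ is exact. Put $X=(L_1\bS/p)/p$. It has the form $\Phi(Y\otimes_\Z\F_p)$. The additive $\infty$-category $h_k\cC$ determines the rings $\End(-)_{[0,k-1]}$, so we obtain an $\bE_1$-map $\F_p\to\End(X)_{[0,q-2]}$. The obstruction to lifting it to $\End(X)_{[0,q-1]}$ lies in the cohomology group $\THH^{q+1}(\F_p;\pi_{q-1}\End X)$. This group is zero because $\THH_*(\F_p)$ is even \cite{Bok}. So $\alpha_1\in\pi_{q-1}\bS$ acts trivially on $X$, and hence on its retract $L_1\bS/p$. This is impossible, since $\alpha_1$ generates $\pi_{q-1}L_1\bS=\Z/p$.
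\end{proof}

\subsection{The large categories and the $E$-local case}

\begin{proof}[Proof of Theorem~\ref{thm:big}]
Compactness is detected in the homotopy category. So a $k$-equivalence between $\cFr$ and $\cSp$ restricts to compact objects, and Proposition~\ref{prop:necessary} applies.

For $k\ge2$, a $k$-equivalence between $\Frnp$ and $\Spnp$ is exact. It therefore takes $\cFr^\omega$ onto a nonzero thick subcategory $\cC$ of $\Spnp^\omega$. By the thick subcategory theorem \cite[Theorem 6.9]{HS99}, $\cC$ contains $\cSp^\omega$, and Proposition~\ref{prop:necessary} applies again.

For $n\ge2$ the number $\kappa(n,p)$ is odd. So if $k$ is even or $n=1$, the inequality $k\le\kappa(n,p)$ is equivalent to $k\le2p-2-n^2-n$. In that range the two equivalences exist by \cite{Aam} and \cite[Theorem 8.13]{PP}.
\end{proof}

\end{document}
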